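# Beyond prime-number growth for periodic orbits of Hamiltonian diffeomorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let P(T) count the periodic orbits of a Hamiltonian diffeomorphism with minimal period at most T. The proofs of the Conley and Hofer–Zehnder conjectures give P(T) ≳ T/log T. Albach, Hryniewicz and Oancea asked whether the growth exponent is always at least 2. We prove this for nondegenerate maps of CPⁿ with more than n+1 periodic points, and for maps of atoroidal manifolds with a homologically essential non-contractible fixed point. On symplectically aspherical manifolds we prove exponent 3/2 for every map, and exponent 2 outside an explicit nowhere dense set.

## 1. Introduction

Let φ be the time-one map of a 1-periodic Hamiltonian H on a closed connected symplectic manifold (M²ⁿ, ω). We write f ≳ g if f(T) ≥ c·g(T) for all large T, where c > 0 may depend on φ.

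For an isolated fixed point x, let HF(x) be its local Floer homology, ind(x) its Lefschetz index, A(x) its action and Δ(x) its mean index. Call x *visible* if HF(x;ℚ) ≠ 0. Nondegenerate points are visible.

### Previous results

Infinitely many periodic orbits are known to exist in the following three settings.

- M is symplectically aspherical, that is, ω and c₁ vanish on π₂(M). This is due to Salamon–Zehnder [SaZ] in the weakly nondegenerate case, Hingston [Hi] for tori, and Ginzburg [Gi] in general.
- M = CPⁿ and φ has more than n+1 fixed points, counted homologically (Shelukhin [Sh]).
- M is atoroidal, that is, ω vanishes on all tori, and φ has a visible fixed point whose trajectory is nonzero in H₁(M;ℝ) (Gürel [Gü], Ginzburg–Gürel [GG4]).

In dimension at least 4, the best general lower bound in each setting is of order T/log T; see [GG3, AHO]. Albach, Hryniewicz and Oancea [AHO] ask whether

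$$\liminf_{T\to\infty}\frac{\log P(T)}{\log T}\ge 2$$

on tori and aspherical manifolds (their Problem 2), and on CPⁿ when there are infinitely many orbits (Problem 3). They also raise the question in the presence of a non-contractible fixed point. For S² the answer is yes, by work of Albach reported in [AHO].

### New results

**Theorem 1.** Let M be CPⁿ, or any closed monotone manifold whose even quantum homology over ℚ is semisimple. Suppose φ has finitely many fixed points, and the contractible ones satisfy Σ dim HF(x;ℚ) > dim H_*(M;ℚ). Then there is c > 0 such that, for every large prime p with Fix(φᵖ) finite,

$$\sum_O \dim HF(y_O;\mathbb F_p)\ \ge\ cp .$$

Here O runs over the orbits of minimal period p, and y_O is one point of O.

In particular, if all periodic points of φ ∈ Ham(CPⁿ) are nondegenerate, then either φ has exactly n+1 periodic points or P(T) ≳ T²/log T.

**Theorem 2.** Every Hamiltonian diffeomorphism of a closed symplectically aspherical manifold satisfies P(T) ≳ T^{3/2}/log T.

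**Theorem 3.** Let M be symplectically aspherical and Fix(φ) finite. There is c > 0 such that φ has at least cp orbits of minimal period p for every large prime p, unless its contractible fixed points satisfy all of the following.

- (a) For every Δ₀ ≠ 0, the Lefschetz indices of the points of mean index Δ₀ sum to zero.
- (b) For every visible x with Δ(x) ≠ 0 there is a visible y with Δ(y) = Δ(x) and A(y) ≠ A(x).
- (c) Σ_{Δ(x)=0} dim HF(x;ℚ) ≥ dim H_*(M;ℚ).

Consequently P(T) ≳ T²/log T for a C²-open, C^∞-dense set of Hamiltonians. If dim M = 4 and b₁(M) > 0, for example on T⁴, this bound holds for every φ with nondegenerate fixed points.

**Theorem 4.** Let M be atoroidal, and let φ have an isolated visible fixed point whose trajectory is nonzero in H₁(M;ℝ). Then P(T) ≳ T²/(log T)².

Theorem 1 settles Problem 3 for nondegenerate maps. Theorem 4 settles the non-contractible question in Gürel's setting.

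Two things remain open. For degenerate maps of CPⁿ, Theorem 1 needs its homological hypothesis and counts with multiplicity. For Problem 2, a gap between 3/2 and 2 remains for maps all of whose iterates satisfy (a)–(c). Theorems 2–4 count geometrically distinct orbits, however degenerate.

### Method

On the torus, the Floer-theoretic properties we use have a finite-dimensional analogue in Golé's discretization [Go], which builds on an idea of Le Calvez: decompose the map into twist maps and add their generating functions. The resulting function for φᴺ has a cyclic symmetry, and it changes by a bounded amount when N increases by one. The symmetry forces long stretches of homology for φᵖ. The bounded change transports that homology to many nearby periods.

Comparing nearby prime periods is Gürel's idea [Gü]. Combining Smith theory with a bound on bar lengths is Shelukhin's [Sh]. Condition (a) is in the spirit of Ginzburg–Kerman [GK]. The new steps are:

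- counting generators over the group ring instead of dimensions (§4);
- Smith theory in a band of degrees (§5);
- counting over all pairs of primes at once (§7).

### A reduction

If an iterate has infinitely many fixed points, then P(T) is eventually infinite. So we assume that the iterates under discussion have finitely many. Since P_{φᵏ}(T) ≤ k·P_φ(kT), it suffices to prove a lower bound on P for any one iterate of φ.

## 2. The discrete action on the torus

Let M = ℝ²ⁿ/ℤ²ⁿ. Cut the lifted isotopy into pieces, φ = G_{s−1}∘…∘G₀, with each Gᵢ C¹-close to the identity. As in [Go, Lemma 3.4], write Gᵢ = h∘(h⁻¹Gᵢ), where h(q,p) = (q+p,p).

Both factors are twist maps. Their generating functions are ½|Q−q|² and −½|Q−q|² + fᵢ(q,Q), with fᵢ periodic under ℤ²ⁿ. Adding them along φᴺ, with the indices of fᵢ read modulo s, gives

$$W_N=\mathcal Q_{sN}+\sum_{i\in\mathbb Z/sN}f_i(x_i,y_i),\qquad \mathcal Q_k=-\sum_{i\in\mathbb Z/k}y_i\cdot(x_{i+1}-x_i).$$

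This is a function on E_N = (ℝ²ⁿ)^{sN}/ℤ²ⁿ. Its critical points are the contractible fixed points of φᴺ. It is a fibrewise nondegenerate quadratic form over T²ⁿ plus a C¹-bounded function, so Morse theory applies. It has two properties.

**Symmetry.** The shift i ↦ i+s generates a ℤ/p-action on E_p preserving W_p. Its fixed set is E₁, on which W_p = pW₁.

**Stability.** We have 𝒬_{k+1} = 𝒬_k + (y_k−y_{k−1})·(x_k−x₀). So W_{N+1} differs from a quadratic stabilization of W_N by at most Σ_{i<s} max|fᵢ|, independently of N.

On a general manifold, the groups H_{j+nsN}({W_N ≤ b},{W_N ≤ a}) are replaced by filtered Floer homology. The two properties become (F5) and (F3) below. The proofs are written in that language.

## 3. Results used

Coefficients lie in a field. Fix_N denotes the set of contractible fixed points of φᴺ. A *window* is an interval whose endpoints are not action values.

In the monotone case orbits are capped. Recapping shifts actions by λℤ, where λ > 0, and the barcode consists of the translates of finitely many bars. Statements about degrees are used only in the aspherical case.

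**(F1) Indices** [SaZ, GG2]. A and Δ are constant along orbits and homogeneous under iteration. Under a small nondegenerate perturbation, y splits into points whose Conley–Zehnder indices μ satisfy |μ−Δ(y)| ≤ n. Hence HF_j(y) = 0 when |j−Δ(y)| > n. If y is nondegenerate, then |μ(y)−Δ(y)| < n. The Euler characteristic of HF(y) is (−1)ⁿ ind(y).

**(F2) Filtered homology** [Gi, GG2]. The groups HF^I(φᴺ) fit into the exact sequences of triples. If I contains a single action value, HF^I is the direct sum of the local homologies at that value. In the aspherical case HF_j^ℝ = H_{j+n}(M).

In particular, the left endpoint of a bar of degree j is the action of a point y with HF_j(y) ≠ 0.

**(F3) Stability** [PS]. Fix C > max|H| and put ε = C|N−N′|. In the aspherical and atoroidal cases, every bar of φᴺ longer than 2ε is matched with a bar of φ^{N′} whose endpoints are within ε of its own. The matching preserves the free homotopy class and, in the aspherical case, the degree.

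**(F4) Iteration** [GG2, SS]. For x ∈ Fix₁ and all large primes p, the iterate xᵖ ∈ Fix_p satisfies ind(xᵖ) = ind(x) and

dim HF(xᵖ;𝔽_p) = dim HF(x;𝔽_p) = dim HF(x;ℚ).

The last equality follows from universal coefficients.

**(F5) Smith theory** [Se, SZ, Sh]. Let p be an odd prime and use coefficients 𝔽_p. The time shift σ generates a ℤ/p-action on HF^I(φᵖ). It commutes with the maps in (F2) and carries HF(y) to HF(φ(y)).

Let ψ be a Hamiltonian diffeomorphism with ψᵖ nondegenerate, and let K = 𝔽_p((u)). There is a Tate complex CF(ψᵖ)⊗K⟨θ⟩, whose differential d₀+d₁+⋯ does not increase action. Give θ weight 1 and u weight 2. The term dᵢ raises the weight by i and changes μ by i−1. The term d₀ is the Floer differential, and d₁ induces alternately 1−σ and 1+σ+⋯+σ^{p−1}.

Let t(I) be half the K-dimension of the homology of this complex in the window I. The equivariant pants product is a filtered isomorphism on Tate homology. We use three forms of this statement.

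- (a) If M is aspherical, t(pI) = dim HF^I(ψ) [SZ, main theorem].
- (b) If M is monotone, then modulo recapping the Tate barcode has two bars of length pℓ for each bar of ψ of length ℓ ≤ ∞ [Sh, proof of Theorem D].
- (c) If M is atoroidal and 𝔣 is a free homotopy class, dim HF^{pI}(φᵖ;𝔣ᵖ) ≥ dim HF^I(φ;𝔣). The reference loop of 𝔣ᵖ is the p-fold cover of that of 𝔣. This is the Smith inequality of [SZ], with the product for non-contractible classes constructed in [Su].

The spectral sequence of the weight filtration has as its second page the Tate cohomology of ℤ/p with coefficients in HF^I(ψᵖ). Therefore

$$t(I)\le\#\{\text{Jordan blocks of }\sigma\text{ on }HF^I(\psi^p)\text{ of size}<p\}.\tag{1}$$

**(F6) Degenerate maxima** [Gi], [GG1, Theorem 1.17]. Let M be aspherical, with coefficients ℚ. If Δ(x) = 0 and HF_n(x) ≠ 0, then HF^I_{n+1}(φᵏ) ≠ 0 for some k and some window I.

**(F7) Bounded bars** [Sh, Theorem B]. For M as in Theorem 1 there is β such that, for all large p, every finite bar over 𝔽_p of every Hamiltonian diffeomorphism has length at most β. Here one uses that semisimplicity over ℚ passes to 𝔽_p for large p [Sh].

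## 4. Proof of Theorem 1

For a finite-dimensional 𝔽_p[ℤ/p]-module V, let g(V) be the number of Jordan blocks of σ. Thus

g(V) = dim ker(1−σ) = dim coker(1−σ),

which is also the minimal number of generators of V. The two formulas show that g does not increase on passing to submodules or quotients, and that g is subadditive in exact sequences.

Fix a large prime p and put B = dim H_*(M;𝔽_p) = dim H_*(M;ℚ). Modulo recapping, the number of finite endpoints of bars of φ is Σ dim HF(x;𝔽_p) > B. So φ has a finite bar. The action spectrum of φ is discrete and periodic, so the length of this bar is at least some 2δ > 0 independent of p.

Choose a outside the action spectrum of φᵖ. Choose ψ close to φ with ψᵖ nondegenerate, so that:

- ψ has a finite bar of length ℓ ≥ δ;
- ψᵖ and φᵖ have the same homology, as ℤ/p-modules, in windows with endpoints in a+λℤ.

Fix an integer k₀ with k₀λ > β. Let b = a+kλ, with k an integer and kλ > pℓ.

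**Lower bound.** The dimension of the homology in a window is the number of bars with exactly one endpoint in it. An infinite bar has k such translates. A bar of length pℓ has at least ⌊pδ/λ⌋ translates containing a, and as many containing b. By (F5b) and (1),

$$Bk+2\lfloor p\delta/\lambda\rfloor\ \le\ t(a,b)\ \le\ g\big(HF^{(a,b)}(\psi^p)\big).\tag{2}$$

**Upper bound.** Let m̃ = Σ dim HF(y_O;𝔽_p), summed over all φ-orbits O ⊂ Fix_p, including the fixed points.

The local homologies of the points of a capped orbit form a module generated by the local homology of one point. Each orbit has k₀ cappings with action in (a, a+k₀λ). By (F2) and subadditivity,

$$g\big(HF^{(a,a+k_0\lambda)}\big)\le k_0\tilde m .$$

Let Z_a and R_a be the kernel and the image of HF^{(−∞,a)}(ψᵖ) → HF^ℝ(ψᵖ). By (F7), every element of Z_a dies before level a+k₀λ. So Z_a is a quotient of HF^{(a,a+k₀λ)}, and g(Z_a) ≤ k₀m̃. In the same way g(Z_b) ≤ k₀m̃.

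Consider the map HF^{(−∞,a)} → HF^{(−∞,b)}. Its kernel lies in Z_a. Its cokernel surjects onto R_b/R_a, with kernel a quotient of Z_b. Also dim R_b/R_a = Bk. The exact sequence of the pair therefore gives

$$g\big(HF^{(a,b)}(\psi^p)\big)\le Bk+2k_0\tilde m.\tag{3}$$

By (2) and (3), m̃ ≥ ⌊pδ/λ⌋/k₀. By (F4), the fixed points contribute a bounded amount to m̃. This proves the first assertion.

Now let all periodic points of φ ∈ Ham(CPⁿ) be nondegenerate. There are at least n+1 fixed points. If there are more than n+1 periodic points, some iterate satisfies the hypothesis of the theorem. Every local homology has rank one, so that iterate has at least cp orbits of period p for all large primes p. Finally Σ_{p≤T} p ≳ T²/log T. ∎

## 5. Smith theory in a band of degrees

In §5 and §6, M is aspherical, p is a large prime, and coefficients are 𝔽_p.

Call an integer j a *gap* if |j−Δ(y)| > n for every y ∈ Fix_p. A *band* is an interval J = [j₋,j₊] whose endpoints are gaps. Put

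$$HF^I_J=\bigoplus_{j\in J}HF^I_j(\varphi^p),\qquad e_J(I)=\sum_{\substack{x\in \mathrm{Fix}_1\\ pA(x)\in I,\ p\Delta(x)\in J}}\dim HF(x).$$

**Proposition 5.** For every band J there are numbers t_J(I) ≥ 0 with the following properties.

1. t_J(I) ≤ dim HF^I_J.
2. For a < b < c, each of t_J(a,b), t_J(b,c), t_J(a,c) is at most the sum of the other two.
3. t_J(I) ≤ e_J(I). Equality holds if all points contributing nontrivially to e_J(I) have the same action.
4. If J ⊃ [−n,n], then t_J(ℝ) = dim H_*(M).

*Proof.* The action spectrum of φᵖ is finite. Choose one point in each component of its complement; it suffices to treat windows with these endpoints. Choose ψ close to φ with ψᵖ nondegenerate. By (F1), no generator of CF(ψᵖ) has index j₋ or j₊.

The term d₀ lowers the index by one, and no other dᵢ lowers it. Hence the generators of index greater than j₋ span a subcomplex of the Tate complex, and so do those of index greater than j₊. We obtain three subquotients, corresponding to the degree ranges J₋ (below J), J, and J₊ (above J).

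Define t_{J₋}(I), t_J(I) and t_{J₊}(I) as half the K-dimensions of their homologies in the window I. The exact sequences give

$$t(I)\le t_{J_-}(I)+t_J(I)+t_{J_+}(I),\tag{4}$$

and t(I) = t_J(I) if the two outer terms vanish.

The d₀-homology of the middle subquotient is HF^I_J. As in (1), t_J(I) is at most the number of Jordan blocks of size less than p in HF^I_J. The same holds for J₋ and J₊. This gives property 1. Property 2 is the exact sequence of a triple. If J ⊃ [−n,n], the outer terms vanish for I = ℝ, so (F5a) gives property 4.

For property 3, first let I contain a single action value of φᵖ. By (F1) and (F2), HF^I_J is the sum of the groups HF(y) with A(y) ∈ I and Δ(y) ∈ J. An orbit of minimal period p contributes a free module, because σ permutes its p summands cyclically. All Jordan blocks of a free module have size p. So (F4) gives t_J(I) ≤ e_J(I), and likewise for J₋ and J₊.

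On the other hand, (F5a) gives t(I) = e_{J₋}(I) + e_J(I) + e_{J₊}(I). By (4), all three inequalities are equalities.

Now cut a general window into windows containing one action value each, and apply property 2. This gives the inequality in property 3. Adjoining a window with t_J = 0 does not change t_J, which gives the equality statement. ∎

**Remark (tori).** In the model of §2 no equivariant Floer theory is needed. The singular chains of ({W_p ≤ b},{W_p ≤ a}) form a complex of 𝔽_p[ℤ/p]-modules. Take its canonical truncation to the degrees J+nsp, and define t_J from the Tate cohomology of this truncation. Truncation preserves the exact triangles because homology vanishes at the gaps. The classical localization theorem, applied to the fixed set E₁ ⊂ E_p, replaces (F5a).

**Narrow bands.** Let m(p) be the number of φ-orbits in Fix_p, and put w(p) = (2n+1)m(p)+n+2. Each orbit prevents at most 2n+1 integers from being gaps. So for every real D there is a band J with

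$$[D-n,\,D+n]\subset J\subset[D-w(p),\,D+w(p)].\tag{5}$$

## 6. Proof of Theorem 3

Suppose the linear lower bound fails. Then w(p) = o(p) along an infinite sequence of primes.

Fix Δ₀, and choose J by (5) with D = pΔ₀. For large p in the sequence, a point x ∈ Fix₁ has pΔ(x) ∈ J exactly when Δ(x) = Δ₀.

If Δ₀ ≠ 0, then J is disjoint from [−n,n], so HF_J^ℝ = 0. Take the Euler characteristic of the part of the Floer complex in degrees J. By (F1) and (F4),

$$0=\sum_{y\in \mathrm{Fix}_p,\ \Delta(y)\in J}\operatorname{ind}(y)\equiv\sum_{x\in \mathrm{Fix}_1,\ \Delta(x)=\Delta_0}\operatorname{ind}(x)\pmod p .$$

Since p is arbitrarily large, (a) follows.

Also t_J(ℝ) = 0, by property 1. If there were visible points of mean index Δ₀, all with the same action, property 3 would give t_J(ℝ) > 0. This proves (b). For Δ₀ = 0, properties 3 and 4 give (c).

**The open dense set.** Let 𝒰 consist of the Hamiltonians with nondegenerate fixed points that have the following property: there is x ∈ Fix₁ with Δ(x) ≠ 0 such that all points of Fix₁ of mean index Δ(x) have the same Lefschetz index. Condition (a) fails on 𝒰. The set 𝒰 is C²-open because Δ is continuous.

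For density, first perturb H so that all fixed points are nondegenerate with simple eigenvalues. A non-hyperbolic fixed point then has a simple pair of non-real eigenvalues on the unit circle. Rotating this pair slightly changes its mean index. We can do this independently at each fixed point, by a small perturbation of H near its trajectory.

So we may assume that the non-hyperbolic points have distinct irrational mean indices. A hyperbolic point has Δ = μ, so its mean index determines its Lefschetz index. Finally, HF_n^ℝ ≠ 0 gives a point x with μ(x) = n, and Δ(x) > 0 by (F1). Thus the perturbed Hamiltonian lies in 𝒰.

**Dimension four.** Let x be nondegenerate with ind(x) = −1, that is, det(1−dφ_x) < 0. Then dφ_x has exactly one pair of positive real eigenvalues. The other pair is negative, or lies on the unit circle away from 1. The first pair contributes 0 to Δ(x) modulo 2, and the second does not. Hence Δ(x) ≠ 0.

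So every point with Δ = 0 has Lefschetz index +1. The indices of all points of Fix₁ sum to χ(M). If (a) holds, there are therefore exactly χ(M) points with Δ = 0. When b₁(M) > 0 we have χ(M) < dim H_*(M;ℚ), so (c) fails. ∎

## 7. Transporting bars between periods

Let T be large, L = log T, and let 𝒫 be the set of primes in (T/2,T]. Then |𝒫| ≥ T/(3L). Call p ∈ 𝒫 *typical* if

$$\#\{q\in\mathcal P:|q-p|\le r\}\ \ge\ \frac r{100L}\qquad\text{for all }0\le r\le T.$$

**Lemma 6.** At most T/(20L) primes in 𝒫 are not typical.

*Proof.* For each such p, choose a radius r_p violating the inequality. The intervals [p−r_p, p+r_p] lie in [−T,2T]. A minimal subfamily with the same union covers each point at most twice, so its radii sum to at most 3T. The union therefore contains at most 3T/(100L) primes of 𝒫. ∎

**Lemma 7.** Let p be typical and 0 < δ ≤ C. Suppose a family of bars of φᵖ covers all but finitely many points of an interval U of length δp. Then there are at least δp/(600CL) pairs (q,O), where q ∈ 𝒫 and O ⊂ Fix(φ^q) is a φ-orbit, with the following property. The orbit O lies in the free homotopy class of one of these bars and, in the aspherical case, has nonzero local homology in the degree of that bar.

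*Proof.* Choose a minimal subfamily I₁,…,I_k whose closures cover the closure of U. Order it by left endpoints α₁ < ⋯ < α_k, and put ℓᵢ = |Iᵢ∩U|. Then Σℓᵢ ≥ δp. By minimality, ℓᵢ > 0 and α_{i+2} − αᵢ ≥ ℓᵢ.

Call (i,q) *admissible* if q ∈ 𝒫 and |q−p| ≤ ℓᵢ/(3C). Since p is typical, there are at least δp/(300CL) admissible pairs.

For such a pair, ε = C|q−p| is at most ℓᵢ/3. Apply (F3), keeping the same coefficient field for both periods. It matches Iᵢ with a bar of φ^q. By (F2) we obtain an orbit O with the required property and |A(O)−αᵢ| ≤ ε.

If (i,q) and (i′,q) are admissible and i′ ≥ i+2, then α_{i′} − αᵢ ≥ ℓᵢ > 2ε. The two resulting orbits have different actions. So each pair (q,O) arises at most twice. ∎

At most T·|Fix(φ)| pairs (q,O) with q ∈ 𝒫 have O a fixed point of φ. In every other pair, O has minimal period q. So the remaining pairs are distinct orbits counted by P(T).

### Proof of Theorem 2

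**Step 1: a visible point with nonzero mean index.** Since HF_n^ℝ(φ;ℚ) ≠ 0, some x ∈ Fix₁ has HF_n(x;ℚ) ≠ 0. If Δ(x) = 0, then (F6) and (F2) give a fixed point y of an iterate with HF_{n+1}(y;ℚ) ≠ 0. By (F1), Δ(y) ≥ 1.

After passing to an iterate, we may thus assume that φ has a visible point x ∈ Fix₁ with Δ₀ = Δ(x) ≠ 0. Put a₀ = A(x). Choose 0 < δ ≤ C so that a₀ is the only action value of φ in [a₀−δ, a₀+δ].

**Step 2: bars in a narrow band cover a long interval.** Let p be a large prime, and choose J by (5) with D = pΔ₀. Take any two non-action values

a₋ ∈ (p(a₀−δ), pa₀) and a₊ ∈ (pa₀, p(a₀+δ)).

Property 3 of Proposition 5 gives t_J(a₋,a₊) > 0. By properties 2 and 1,

$$HF_J^{(-\infty,a_-)}\ne0\quad\text{or}\quad HF_J^{(-\infty,a_+)}\neq0 .$$

If the first group vanishes for some a₋, the second is therefore nonzero for every a₊. So one of the two intervals, each of length δp, is covered up to finitely many points by bars of φᵖ over 𝔽_p with degrees in J.

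**Step 3: counting.** Suppose at least T/(10L) primes p ∈ 𝒫 have m(p) > √T. Then P(T) ≥ (√T − |Fix(φ)|)·T/(10L), as required.

Otherwise, Lemma 6 leaves at least T/(6L) typical primes with m(p) ≤ √T. For each such p, Step 2 and Lemma 7 give at least δT/(1200CL) pairs (q,O). By (F1) and (5), they satisfy

$$|\Delta(O)-p\Delta_0|\le w(p)+n\le C_1\sqrt T ,$$

where Δ(O) is the mean index as a fixed point of φ^q and C₁ depends only on n.

Since Δ₀ ≠ 0, a given pair (q,O) can arise only from primes p in an interval of length 2C₁√T/|Δ₀|. By the Brun–Titchmarsh inequality, such an interval contains at most C₂√T/L primes, with C₂ independent of T. The number of distinct pairs is therefore at least

$$\frac{T}{6L}\cdot\frac{\delta T}{1200\,CL}\cdot\frac{L}{C_2\sqrt T}\ \gtrsim\ \frac{T^{3/2}}{\log T}.$$

Discarding the at most T·|Fix(φ)| pairs that come from fixed points completes the proof. ∎

### Proof of Theorem 4

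Let 𝔣 be the free homotopy class of the given point and a₀ its action. Choose 0 < δ ≤ C so that a₀ is the only action value in the class 𝔣 within [a₀−δ, a₀+δ].

For a₋ and a₊ as in Step 2, (F5c) and (F2) give HF^{(a₋,a₊)}(φᵖ;𝔣ᵖ) ≠ 0. By the exact sequence, the homology below a₋ or the homology below a₊ is nonzero. As before, bars in the class 𝔣ᵖ cover an interval of length δp, up to finitely many points.

By Lemma 7, every typical p yields at least δT/(1200CL) pairs (q,O) for which the q-periodic trajectory of O lies in 𝔣ᵖ. The classes 𝔣ᵖ are pairwise distinct, because 𝔣 is nonzero in H₁(M;ℝ). So no pair arises from two different primes p.

There are at least T/(4L) typical primes. Hence there are ≳ T²/L² pairs, and discarding those that come from fixed points proves the theorem. ∎

## References

- [AHO] B. Albach, U. Hryniewicz, A. Oancea, contribution to *Open problems in billiards and quantitative symplectic geometry*, arXiv:2602.12896.
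- [Gi] V. Ginzburg, *The Conley conjecture*, Ann. of Math. 172 (2010).
- [GG1] V. Ginzburg, B. Gürel, *Action and index spectra and periodic orbits in Hamiltonian dynamics*, Geom. Topol. 13 (2009).
- [GG2] V. Ginzburg, B. Gürel, *Local Floer homology and the action gap*, J. Symplectic Geom. 8 (2010).
- [GG3] V. Ginzburg, B. Gürel, *The Conley conjecture and beyond*, Arnold Math. J. 1 (2015).
- [GG4] V. Ginzburg, B. Gürel, *Non-contractible periodic orbits in Hamiltonian dynamics on closed symplectic manifolds*, Compos. Math. 152 (2016).
- [GK] V. Ginzburg, E. Kerman, *Homological resonances for Hamiltonian diffeomorphisms and Reeb flows*, IMRN (2010).
- [Go] C. Golé, *Periodic orbits for Hamiltonian systems in cotangent bundles*, arXiv preprint (1992).
- [Gü] B. Gürel, *On non-contractible periodic orbits of Hamiltonian diffeomorphisms*, Bull. Lond. Math. Soc. 45 (2013).
- [Hi] N. Hingston, *Subharmonic solutions of Hamiltonian equations on tori*, Ann. of Math. 170 (2009).
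- [PS] L. Polterovich, E. Shelukhin, *Autonomous Hamiltonian flows, Hofer's geometry and persistence modules*, Selecta Math. 22 (2016).
- [SaZ] D. Salamon, E. Zehnder, *Morse theory for periodic solutions of Hamiltonian systems and the Maslov index*, Comm. Pure Appl. Math. 45 (1992).
- [Se] P. Seidel, *The equivariant pair-of-pants product in fixed point Floer cohomology*, Geom. Funct. Anal. 25 (2015).
- [Sh] E. Shelukhin, *On the Hofer–Zehnder conjecture*, Ann. of Math. 195 (2022).
- [SS] M. Shub, D. Sullivan, *A remark on the Lefschetz fixed point formula for differentiable maps*, Topology 13 (1974).
- [Su] Y. Sugimoto, *On the Hofer–Zehnder conjecture for non-contractible periodic orbits in Hamiltonian dynamics*, arXiv:2102.05273.
- [SZ] E. Shelukhin, J. Zhao, *The ℤ/pℤ-equivariant product-isomorphism in fixed point Floer cohomology*, J. Symplectic Geom. 19 (2021).
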